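# The smoothing components of a cusp singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the smoothing components of every cusp surface singularity. Each deformation type of Looijenga pair $(Y,D)$, with $D$ the dual cycle, contributes exactly $|H_1(Y\setminus D,\mathbb Z)|$ components, and automorphisms of the cusp permute these transitively. The classification follows from a global Torelli theorem for deformations of the cusp.

## 1. Introduction

A *cusp* $(X,p)$ is a normal surface singularity resolved by a cycle of rational curves. Let $D$ be the cycle of the dual cusp. A *Looijenga pair* $(Y,D)$ is a smooth rational surface containing $D$ as an anticanonical divisor. We fix a labelling and an orientation of $D$, and all isomorphisms and deformations preserve them.

**Previous results.** Looijenga [Lo] attached a deformation type of pairs $(Y,D)$ to each smoothing component of $(X,p)$. He analysed the case of multiplicity at most 5, where there is a single component. Gross–Hacking–Keel [GHK1] and Engel [En] proved his conjecture that the cusp is smoothable whenever such a pair exists.

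The best general result on components is due to Engel and Friedman [EF]: every deformation type occurs. This gives a lower bound for the number of components. They note that the bound is not sharp, and they expect all components of one type to be isomorphic. The conjecture that components up to isomorphism correspond to deformation types is stated in [Li]. The lower bound is still the result quoted in [Ji]. Park and Shin [PS] recently proved a classification for a related class of rational singularities, the quotient cusps with reduced fundamental cycle.

**New results.** Let $S$ be the semi-universal base of $(X,p)$. A finite group $A$ of torus translations acts on the cusp and on $S$ (§2.2).

**Theorem A.** *For each deformation type of Looijenga pair $(Y,D)$, exactly $|H_1(Y\setminus D,\mathbb Z)|$ smoothing components have that type, and $A$ permutes them transitively. Thus smoothing components modulo $A$ correspond bijectively to deformation types, and the total number of smoothing components is*
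$$\sum_{[(Y,D)]}|H_1(Y\setminus D,\mathbb Z)|.$$

Blowing up a node of $D$ (a *corner blow-up*) does not affect this statement. We therefore assume that $D=\sum D_i$ has at least three components. An *interior blow-up* is a blow-up at a smooth point of the anticanonical curve.

Fix a *generic* pair $(Y,D)$, that is, one with no $(-2)$-curve disjoint from $D$. Let $\Lambda=\{D_i\}^\perp\subset\operatorname{Pic}Y$ and let $\Gamma$ be the monodromy group. Let $\mathcal E$ be the set of classes of *interior* $(-1)$-curves, meaning those not contained in $D$.

For a period $\varphi\in\operatorname{Hom}(\Lambda,\mathbb C^*)$, define $\lambda\in\Lambda_{\mathbb R}$ by $\lambda\cdot\alpha=-\log|\varphi(\alpha)|$. Define the *depth* $\delta$ and the region $O_M$ by
$$\delta=\min\Big(\lambda^2,\ \inf_{E\in\mathcal E}\lambda\cdot E\Big),\qquad O_M=\{\varphi:\delta>M\}.$$
Let $S_Y$ be the union of the components of type $(Y,D)$. Let $S_Y^\circ\subset S_Y$ be the locus of fibres with at most rational double points (RDPs).

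**Theorem B.**

1. *A sequence in $S_Y^\circ$ tends to $0$ if and only if the depth of its periods tends to $+\infty$.*
2. *For $M\gg0$, the period map induces an isomorphism $\{s\in S_Y^\circ:\delta>M\}/A\cong O_M/\Gamma$.*
3. *The local ring of the normalization of $(S_Y/A,0)$ is the direct limit, as $M\to\infty$, of the rings of bounded $\Gamma$-invariant holomorphic functions on $O_M$.*

We do not claim that the components are normal, and we do not describe all their boundary strata. The proofs do not use the existence theorems of [GHK1, En, EF].

**Method.** Two of our steps resemble devices of Doi and Yotsutani [DY]. They smooth possibly non-Kähler surfaces by gluing explicit local smoothings whose logarithmic volume forms match. They also treat the volume form as a closed 2-form that can be cut off along a neck. We use a gluing to deform one cusp to another (§3), and a cut-off to show that the period map is proper (§4). Our gluing is holomorphic, so their correcting PDE is not needed.

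Properness gives the period map a degree. We show that an interior blow-up of $(Y,D)$ does not change the suitably normalized degree, although it changes the cusp. Any two pairs have a common blow-up up to deformation, so it suffices to compute the degree for one cusp.

## 2. Background

### 2.1. Looijenga pairs

The orientation gives coordinates $x_i$ on $D_i\setminus\{\text{nodes}\}\cong\mathbb C^*$, unique up to scale, with $x_i\to0$ at $D_i\cap D_{i+1}$. We identify $\operatorname{Pic}^0D$ with $\mathbb C^*$ by $\mathcal O(\xi-\xi')\mapsto x_i(\xi)/x_i(\xi')$.

A *marking* of a pair $(Z,D)$ is a parallel transport $\operatorname{Pic}Y\to\operatorname{Pic}Z$. Its *period* is $\varphi(\alpha)=\alpha|_D$. Let $W_Z$ be the group generated by reflections in the $(-2)$-curves disjoint from $D$. We use the following results from [GHK2, Fr, Lo].

**(P1)** After corner blow-ups, every pair is an iterated interior blow-up of a toric pair. On a generic pair, an irreducible curve not in $D$ lies in $\mathcal E$ or has nonnegative square. Every effective class on it is a nonnegative combination of the $D_i$ and elements of $\mathcal E$ [EF, Prop. 1.5].

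**(P2)** Every $\varphi$ is the period of a marked pair $Y_\varphi$. This pair is unique up to isomorphism and the action of $W_{Y_\varphi}$ on markings. The group of its automorphisms acting trivially on $\operatorname{Pic}$ is $\operatorname{Hom}(G,\mathbb C^*)$, where
$$G=\operatorname{coker}\Big(\operatorname{Pic}Y\xrightarrow{(\,\cdot D_i)}\bigoplus_i\mathbb Z\Big)=H_1(Y\setminus D,\mathbb Z).$$
A *root* is a class in $\Lambda$ represented by a $(-2)$-curve on some marked pair. The reflection in a root $\alpha$ with $\varphi(\alpha)=1$ lies in $W_{Y_\varphi}$.

**(P3)** The period map is a local isomorphism on $\operatorname{Def}(Z,D)$. Contracting all $(-2)$-curves disjoint from $D$ gives a pair with deformation space $\operatorname{Def}(Z,D)/W_Z$. Let $\Omega$ be the volume form with poles on $D$ and integral $1$ over the torus $\gamma$ around a node. Then $\varphi(\alpha)=\exp(\pm2\pi i\int_\alpha\Omega)$.

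By (P1), for $M>0$ the set $\{\lambda:\delta>M\}$ lies in the positive cone. It is convex, and it contains large multiples of the projection of an ample class. It is open by the following consequence of the Hodge index theorem.

**(P4)** For a compact subset $K$ of the positive cone and a constant $c$, only finitely many integral classes $\alpha$ of given square satisfy $|\alpha\cdot\lambda|\le c$ for some $\lambda\in K$.

### 2.2. The Inoue surface

Let $D$ have length $\ell$. Put $N=\mathbb Z^2$ and $T=N\otimes\mathbb C^*$. Starting from a basis $n_0,n_1$, define $n_i\in N$ by $n_{i-1}+n_{i+1}=-D_i^2\,n_i$, and define $\sigma\in SL(N)$ by $\sigma n_i=n_{i+\ell}$. Since $D$ is negative definite, $\sigma$ has eigenvalues $\varepsilon>1$ and $\varepsilon^{-1}$.

Choose corresponding eigencoordinates $v_1,v_2$ on $N_{\mathbb R}$ such that the $n_i$ subdivide $C^-$, where $C^\pm=\{v_1>0,\ \pm v_2>0\}$. Write characters of $T$ as $z^m=\exp(i\,m(\theta+iv))$, and put
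$$V^\circ=\{z\in T:v_1>0\}/\langle\sigma\rangle,\qquad u=v_1v_2.$$
The function $u:V^\circ\to\mathbb R$ is proper.

Invariant fans on $C^-$ and $C^+$ compactify $V^\circ$ by two cycles, $D$ at $u=-\infty$ and $F$ at $u=+\infty$. The result $V$ is a hyperbolic Inoue surface, up to corner blow-ups. Its only curves lie in $D+F=-K_V$. Contracting $F$ gives a surface $\overline V$ with the cusp $p$ [Lo, III.2]. An arbitrary invariant rational fan on $C^+$ gives a partial resolution of $\overline V$, which we call a *toroidal model*. We take $x_i=z^{m_i}$, where $m_i$ is primitive, vanishes on $n_i$ and is positive on $C^+$.

The logarithmic tangent bundle of $(V,D+F)$ is $L\oplus L^{-1}$, where $L$ is flat with holonomy $\varepsilon$. We have
$$H^*(V,L^k)=0\qquad(k\neq0).\tag{1}$$
Indeed, $L^k$ is nontrivial because $V$ has no nonzero holomorphic 1-form. Since $D+F$ is negative definite and contains all curves, $h^0=0$. Duality gives $h^2=0$, and $\chi=0$. The same vanishing holds on toroidal models, since their singularities are rational.

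The automorphism group of $(\overline V,D)$ is $A=\{b\in T:\sigma b=b\}$. To see this, lift an automorphism to the coordinates $\theta_k+iv_k$. Its Jacobian is constant and diagonal by (1). The linear part preserves the labelled rays, so it is a power of $\sigma$.

### 2.3. The universal family

By [Lo, III.2], $(\overline V,D)$ has a universal deformation $\mathcal Z\to S$, and this family is semi-universal for $p$. After shrinking $S$, it has the following properties (see also the introduction of [EF]).

- It is trivial on a neighbourhood $\mathcal N=D\cup\{u<-u_0\}$ of $D$.
- The fibres $Z_s$ have $\chi(\mathcal O)=1$. They carry normalized volume forms $\Omega_s$ with poles on $D$, holomorphic in $s$.
- The singularities of $Z_s$ are RDPs and at most one cusp or simple elliptic point.
- It is universal at every point of $S$, by openness of versality and the absence of infinitesimal automorphisms.

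Let $S^\circ$ be the locus of fibres with at most RDPs. Write $\widetilde Z_s$ for the minimal resolution of $Z_s$. For $s\in S^\circ$ it is a Looijenga pair.

We choose $S$ to be $A$-invariant, with the same irreducible components as its germ. We also choose it relatively compact in a larger representative to which our statements apply.

For a pair $(Z,D)$, put
$$I(Z)=\#\{(s,f):s\in S,\ f:(Z_s,D)\xrightarrow{\sim}(Z,D)\}.$$
The group $A$ acts freely on this set, because for small $S$ no nontrivial element acts as the identity on a fibre.

Suppose $s\in S^\circ$ and an interior $(-1)$-curve $E\subset\widetilde Z_s$ meets $D_i$. Some class $kE+\sum a_lD_l$ lies in $\Lambda$, where $k>0$ and the $a_l$ depend only on $i$. The bundles $\mathcal O(D_l)|_D$ do not depend on $s$. Hence
$$\lambda\cdot E=-\log|x_i(E\cap D)|+\mathrm{const}_i.\tag{2}$$

## 3. Fibres with a non-rational singularity

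For $s\notin S^\circ$ we have $\chi(\mathcal O_{\widetilde Z_s})=0$ and $-K_{\widetilde Z_s}=D+F_s$, where $F_s$ is the exceptional cycle or elliptic curve.

**Lemma 1.** *Let $Z$ be a smooth compact surface with $\chi(\mathcal O_Z)=0$ and $-K_Z=D+F$. Here $D$ is a negative definite cycle and $F$ is a disjoint cycle or smooth elliptic curve. Then $Z$ is obtained from a hyperbolic or parabolic Inoue surface by corner and interior blow-ups. If no interior $(-1)$-curve meets $D$, then the Inoue surface is hyperbolic and all the interior blow-ups are on $F$.*

*Proof.* The surface has Kodaira dimension $-\infty$ and irregularity $1$. A blown-up elliptic ruled surface contains no cycle of rational curves, so $Z$ is of class VII.

Each $(-1)$-curve lies in $D+F$ or meets it once. The minimal model therefore contains two cycles, or a cycle and an elliptic curve. By Nakamura [Na] it is respectively a hyperbolic or a parabolic Inoue surface.

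If there is an interior blow-up on $D$, the last one gives an interior $(-1)$-curve meeting $D$. If there is none, the image of $D$ is negative definite. This excludes the parabolic case, where the cycle has square zero. ∎

Let $e(s)$ be the Euler number of $\widetilde Z_s\setminus(D\cup F_s)$. It equals the number of interior blow-ups in Lemma 1. Put
$$\Sigma=\{s:Z_s\text{ has a cusp and }e(s)\le1\}.$$
Given $i$, let $D'$ be the cycle obtained by raising $D_i^2$ by one. If $D'$ is negative definite, we use primes for its associated objects. We write $Z(\xi)$ for the blow-up of $\overline V{}'$ at the point of $D_i'$ with coordinate $\xi\in\mathbb C^*$.

**Proposition 2.** *After shrinking $S$, the following hold.*

(a) *$e(s)=1$ for all $s\in\Sigma\setminus\{0\}$.*

(b) *If $s\in\Sigma$ and an interior $(-1)$-curve of $\widetilde Z_s$ meets $D_i$, then $D'$ is negative definite and $Z_s\cong Z(\xi)$ for some $\xi$.*

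(c) *If $D'$ is negative definite and $|\xi|$ is small, then $I(Z(\xi))=|A|$.*

Adjacencies between cusps were found by Wahl [Wa]. According to [EF], Hacking has shown that Wahl's list is complete. We need the exact count in (c).

*Proof.* **Step 1: gluing data.** Let $m$ be a primitive character positive on $C^+$, and let $n\in C^-$ be the primitive vector with $m(n)=0$. After corner blow-ups, $n$ is a ray of the fan of $D$. Choose torus coordinates $x=z^m$ and $y$ in which $n=(0,1)$. Write $n(c)=(1,c)\in T$, and put
$$\mu(x,y)=(x,y/x),\qquad\sigma'=\mu\sigma.$$
Then $\sigma'$ is the monodromy of the cycle $D'$ obtained by raising the square of the component $D_n$ by one. The rays of $D'$ between $n$ and $\sigma'n$ are the $\mu$-images of those of $D$ between $n$ and $\sigma n$.

A *datum for $m$* is an invariant rational fan on $C^+$ together with one of its cones whose primitive generators are
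$$n'=(q,a),\qquad n''=(q,a+k),\qquad k\ge q.$$
For $v\in C^+$ put $\rho=m(\sigma v)/m(v)$. A matrix calculation gives
$$\operatorname{slope}(\sigma v)-\operatorname{slope}(v)=\frac{\operatorname{tr}\sigma-\rho-\rho^{-1}}{m(\sigma n)},\qquad \operatorname{tr}\sigma'=\operatorname{tr}\sigma-m(\sigma n).$$
If a datum exists, the slope difference at $n'$ is at least $1$, so $\operatorname{tr}\sigma'\ge2$. Equality forces $k=q$ and $\sigma n'=n''$.

Conversely, suppose $\operatorname{tr}\sigma'>2$. Take a primitive $n'\in C^+$ with $\rho=1$. Its orbit defines a datum with $n''=\sigma n'$. In Steps 2–4 we fix a datum and assume $\operatorname{tr}\sigma'>2$.

**Step 2: the glued family.** We insert a toric deformation of Altmann's type [Al] into Kato's construction of $V$ [Ka].

Let $\kappa=\langle n',n\rangle$, and let $U$ be its affine toric surface, with origin $o$. Subdivide $\kappa$ by the rays of our fans from $n'$ to $\sigma n'$ and from $\sigma n$ to $n$. One of the resulting cones is $\sigma\kappa$. Let $r_0<r_1<\dots<r_h$ be the finite slopes of these rays. Note that $r_1-1\ge r_0$.

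Regard $U\times\mathbb C_t$ as toric, with characters $x,y',x+t$. Let $\nu_1,\nu_2,\nu_3$ be the corresponding coordinates on its cone $\kappa\times\mathbb R_{\ge0}$. Subdivide this cone by the planes
$$\nu_2=(r_l-1)\nu_1+\nu_3,\qquad1\le l\le h.$$
We obtain a family of proper modifications $\pi_t:\widehat U_t\to U$.

Define $y$ by $y'=y(1+t/x)$. In the coordinates $(x,y)$, every chart except the first is a constant family. The first chart is
$$\{w_1w_2=w_3^{k-q}(w_3^q+t)\}/(\mathbb Z/q),\tag{3}$$
where $x=w_3^q$, $y'=w_1w_3^a$ and $y=w_3^{a+k}/w_2$.

The map $\pi_0$ is the toric modification with slopes $r_l$. For $t\ne0$, the map $\pi_t$ is the toric modification inserting the slopes $r_l-1$ for $l\geq1$, followed by the blow-up of the point $x=-t$ on $D_n$.

The formula $(x,y)=\sigma(z)$ embeds $U$ as the chart of $\sigma\kappa$. Call this embedding $\sigma_t:U\to\widehat U_t$. Choose $v_0$ on the expanding ray of $\sigma$, and let $B\Subset U$ be the neighbourhood of $o$ defined by $v\in v_0+\operatorname{Int}\kappa$. For small $t$, the map $g_t=\pi_t\sigma_t$ sends $\overline B$ into $B$, and $\pi_t$ is an isomorphism near $\partial B$.

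Glue the two boundary components of $\pi_t^{-1}(\overline B)\setminus\sigma_t(B)$ by $\sigma_t$. The forms $d\log x\wedge d\log y=d\log x\wedge d\log y'$ match. We obtain a proper flat family of anticanonical pairs $(W_t,D+F_t)$. Its central fibre is the toroidal model of the datum.

**Step 3: the fibres for $t\neq0$.** We use the usual tower description of a Kato surface [Dl]. Start with $\pi_t^{-1}(B)$, replace its subset $\sigma_t(B)$ by a copy of $\pi_t^{-1}(B)$, and repeat. Delete the limit point. Then $W_t$ is the orbit space of the shift on this tower. Since $g_t(B)\Subset B$, the iterates of $g_t$ converge to $o$. So it suffices to know the tower over a small neighbourhood of $o$.

Near $o$ we have
$$g_t(z)=\sigma'(z)\,n(t)\,\chi(z),\qquad \chi(z)=n\big(1+x(\sigma z)/t\big).$$
The map $\sigma'$ sends $\kappa$ into itself. It has no rational eigenvector, so it sends both edges into the interior. Consequently $\chi(g_t^lz)\to1$ doubly exponentially near $o$.

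Choose $b\in T$ with
$$\sigma'(b)=b\,n(t).\tag{4}$$
The product
$$\Phi(z)=b\,z\prod_{l\ge0}\sigma'^{\,-l-1}\big(\chi(g_t^lz)\big)$$
converges near $o$ and satisfies $\Phi g_t=\sigma'\Phi$. It multiplies each character by a unit, so it is a local automorphism that lifts to every toric modification.

Thus $\Phi$ identifies our tower with the toric tower of $\sigma'$, blown up along one orbit of points. Since $\chi=1$ on the toric boundary, this orbit is represented by the point of $D_n$ with coordinate
$$\xi=-t\,x(b).\tag{5}$$
Hence $W_t$ with $F_t$ contracted is $Z(\xi)$. The solutions $b$ of (4) form an $A'$-torsor. They therefore give all identifications of the blow-down with $\overline V{}'$.

**Step 4: contraction.** A small strongly pseudoconvex neighbourhood of $F_0$ has $h^1(\mathcal O)=1$. In nearby fibres this number is at least $1$, because $F_t$ has arithmetic genus one. By semicontinuity it is constant. The $F_t$ can therefore be contracted in a flat family with central fibre $\overline V$ [Ri]. Let $\iota_m:(\mathbb C,0)\to S$ be the classifying map.

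This map depends only on $m$. Indeed, off $F_0$ the formal structure sheaf consists of the formal functions on $\{v_1>0\}$ that are invariant under
$$z\mapsto\sigma\big(z\,n(1+t/x)\big)$$
and regular along the boundary chain between the open orbits of $n$ and $\sigma n$. This description does not involve the datum. By normality, a formal deformation of $\overline V$ is determined by its restriction to $\overline V\setminus\{p\}$. Universality now determines $\iota_m$.

**Step 5: these curves exhaust $\Sigma$.** The semi-universal deformation of an isolated singularity is algebraizable [El]. By Noether's formula, membership in $\Sigma$ depends only on resolution graphs. So $\Sigma$ is constructible.

Take a nonconstant algebraic arc through $0$ with general point in $\Sigma$, and let $\mathcal X$ be the induced threefold germ. We follow the method of [KSB, §3]. The threefold is Gorenstein, and $(\mathcal X,X)$ is log canonical by inversion of adjunction [Kaw]. Let $\pi:\mathcal W\to\mathcal X$ be the relative canonical model of a resolution, and write
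$$K_{\mathcal W}=\pi^*K_{\mathcal X}-\mathcal F.$$
The divisor $\mathcal F$ is integral and $\mathbb Q$-Cartier. Since $-\mathcal F$ is relatively ample, the negativity lemma shows that $\mathcal F$ is effective and supported on the whole exceptional locus.

The pair $(\mathcal W,\pi^*X+\mathcal F)$ is log canonical. Hence $\mathcal F$ is reduced and has no component in the central fibre $W_0=\pi^*X$. The pair $(\mathcal W,W_0)$ is plt near $W_0$: it is log smooth off $\mathcal F$, and removing $\mathcal F$ raises every discrepancy centred on $\mathcal F$. So $W_0$ is normal [KM, 5.51].

By adjunction, the components of $F_0=\mathcal F|_{W_0}$ have discrepancy $-1$ over the cusp. Such divisors correspond to rational rays of $C^+$. Gluing $\mathcal W$ into the compact family, we conclude that $W_0$ is a toroidal model.

At a node $P$ of $F_0$, write the primitive generators of its cone as $(q,a),(q,a+k)$. The first coordinate $m$ is positive on $C^+$. This follows from relative ampleness of $K_{W_0}$, which makes the polygon through the primitive ray generators convex.

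The index-one cover of $\mathcal W$ at $P$ is canonical, hence Cohen–Macaulay. It therefore restricts to the index-one cover of $W_0$, and $\mathcal F$ becomes Cartier on it. We get an equivariant deformation of the pair $(\{w_1w_2=w_3^k\},\{w_3=0\})$. The semi-universal such deformation is
$$w_1w_2=w_3^k+\sum_{1\le l\le k/q}c_{P,l}\,w_3^{k-lq}.\tag{6}$$
By (1), the logarithmic tangent sheaf of $W_0$ has $H^1=H^2=0$. So the $c_{P,l}$ are coordinates on the formal semi-universal base for deformations of $(W_0,D+F_0)$ of this local form.

Let $e_P$ be the largest $l$ with $c_{P,l}\not\equiv0$ along our arc, and let $e_P=0$ if there is none. This number is independent of the chosen formal or convergent normal form, because $k-qe_P$ determines the singularity of the general covering pair along its boundary.

The right side of (6) has $qe_P$ nonzero roots, counted with multiplicity. The group $\mathbb Z/q$ acts freely where $w_3\neq0$. So the resolved complement of the boundary has local Euler number $e_P$. Away from the nodes the family of pairs is topologically trivial. Therefore $e(s)=\sum_Pe_P$ at a general point of the arc.

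If this sum is zero, the family is formally trivial, contrary to the arc being nonconstant. So the sum is one, and the arc lies on a single axis $c_{P,1}$. The cone of $P$ is then a datum. If $\operatorname{tr}\sigma'=2$, Step 1 shows that the only node of $F_0$ is smoothed, so the general singularity is not a cusp. Hence $\operatorname{tr}\sigma'>2$.

By (3), the family of Step 2 parametrizes this axis. Contracting, we find that the arc lies in the image of $\iota_m$. There are only countably many $m$, so $\Sigma$ has dimension at most one at $0$ and is a finite union of these curves. Step 3 now gives (a). It also gives (b), since $Z(\xi)$ has only one curve not contained in $D$.

**Step 6: the count.** Take $m=m_i$. The pairs $(t,b)$ satisfying (4) form a one-dimensional algebraic group, on which $t\,x(b)$ is a character. On the kernel of this character, (4) reads $\mu\sigma(b)=\mu(b)$. So the kernel is $A$, and (4)–(5) have exactly $|A|$ solutions for each $\xi$. These solutions satisfy $|\xi|=|t|^\varrho$, where
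$$\varrho=1+m\big((\sigma'-1)^{-1}n\big)=\frac{\det(\sigma'-\mu)}{\det(\sigma'-1)}=\frac{\operatorname{tr}\sigma-2}{\operatorname{tr}\sigma'-2}>0.$$
Thus $t$ is small when $\xi$ is small, and Steps 3 and 5 give $1\le I(Z(\xi))\le|A|$. Since $A$ acts freely on the set being counted, (c) follows. ∎

**Lemma 3.** *If $s\notin S^\circ$ and $s\ne0$, then an interior $(-1)$-curve of $\widetilde Z_s$ meets $D$.*

*Proof.* Suppose not. By Lemma 1, $F_s$ is obtained by blow-ups from the cycle dual to $D$, which is the minimal resolution of $p$. Each blow-up raises the degree $-F_s^2$.

This degree is upper semicontinuous. Indeed, by [La] the embedding dimension is $\max(3,-F_s^2)$, and degree $3$ means a triple point. Degrees $1$ and $2$ are double points $z^2=f(x,y)$ with $\operatorname{ord}f=3$ and $\operatorname{ord}f\geq4$ respectively.

So there are no such blow-ups, and $e(s)=0$. This contradicts Proposition 2(a). ∎

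Suppose that points $s_j\in S^\circ$ tend to such an $s$. After a finite base change, the RDPs of $Z_s$ can be resolved simultaneously. By stability of $(-1)$-curves and (2), we obtain:

**(St)** *Each interior $(-1)$-curve of $\widetilde Z_s$ meeting $D$ deforms to $(-1)$-curves $E_j\subset\widetilde Z_{s_j}$ with $\lambda_j\cdot E_j$ bounded.*

## 4. Estimates from the volume form

**Lemma 4.** *Let $s_j\to0$. Let $C_j\subset Z_{s_j}$ be irreducible curves, not contained in $D$, with $C_j\cdot D\le1$. Then $C_j\cdot D=1$ for large $j$, and the coordinate $x_i$ of the point $C_j\cap D$ tends to $0$.*

*Proof.* On $V^\circ$ consider the forms
$$\beta=v_1d\theta_2-v_2d\theta_1,\qquad\eta=d\theta_1/v_1.$$
With $\zeta_k=\theta_k+iv_k$, we have $d\beta=\operatorname{Im}(d\zeta_1\wedge d\zeta_2)$. The $(1,1)$-forms
$$d\eta=v_1^{-2}d\theta_1\wedge dv_1,\qquad(\beta+2u\eta)\wedge du=(v_1d\theta_2+v_2d\theta_1)\wedge(v_1dv_2+v_2dv_1)$$
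are semipositive, and their sum is positive.

Let $\Theta$ be a closed positive $(1,1)$-current on $V^\circ$. Define distributions $a$ and $h$ on $\mathbb R$ by
$$a(f)=\Theta(f(u)\,\beta\wedge du),\qquad h(f)=-\Theta(f(u)\,\eta\wedge du).$$
Evaluating $\Theta$ on $d(f(u)\beta)$ shows that $a$ is a constant. Evaluating it on $d(f(u)\eta)$ shows that $h'=u_*(\Theta\wedge d\eta)\ge0$.

The second semipositive form gives $a-2uh(u)\ge0$ on $\mathbb R$. A nondecreasing function with this property is zero. Hence $a\ge0$. If $a=0$, then $\Theta$ annihilates both semipositive forms. We have shown:
$$a\le0\ \Longrightarrow\ \Theta=0\text{ on }V^\circ.\tag{7}$$

Fix a test function $f$ with integral $1$, supported in $u<-u_0$. Using the trivialization near $D$, put $a_j=\int_{C_j}f(u)\,\beta\wedge du$. The form $d\beta$ vanishes on complex curves, so Stokes' theorem computes $a_j$.

If $C_j$ misses $D$, then $a_j=0$. If it meets $D_i$, then $-a_j$ is the limiting integral of $\beta$ around the intersection point. Along that loop $\theta$ increases by $2\pi n_i$. So $a_j$ is the limit of $2\pi\big(v_1(n_i)v_2-v_2(n_i)v_1\big)$, which is a fixed positive multiple of $-\log|x_i(C_j\cap D)|$.

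If the lemma fails, then $a_j$ is bounded above on a subsequence. Fix a Hermitian metric on $\mathcal Z$, and pass to a limit $\Theta$ of the currents $[C_j]/\operatorname{area}(C_j)$. This is a closed positive current of mass one on $\overline V$. It has no mass at $p$, by the monotonicity formula.

If the areas tend to infinity, (7) shows that $\Theta$ is supported on $D$. If they are bounded, Bishop's theorem shows that $\Theta$ is supported on a curve, hence again on $D$. So $\Theta$ is a nonzero real combination of the $D_i$ with nonnegative coefficients. But $C_j\cdot D_i\ge0$ gives $\Theta\cdot D_i\ge0$ for all $i$. This contradicts negative definiteness. ∎

After shrinking $S$, Lemma 4 shows that no fibre contains a curve disjoint from $D$. In particular, smooth fibres are generic pairs. For $s\in S^\circ$, the map $\widetilde Z_s\to Z_s$ contracts every $(-2)$-curve disjoint from $D$.

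**Lemma 5.** *Let $s_j\in S^\circ$ tend to $s$. If $s\in S^\circ$, then $\lambda_j^2$ is bounded. Otherwise $\lambda_j^2\to+\infty$.*

*Proof.* By (P3), $\lambda^2$ is continuous on $S^\circ$. This proves the first assertion and reduces the second to smooth $Z_{s_j}$.

Fix a collar of $\partial\mathcal N$ inside $\mathcal N$. Its second real homology is spanned by $\gamma$. So $\operatorname{Im}\Omega_{s_j}$ is exact there, with uniformly bounded primitives. Cutting off these primitives gives a closed form that equals $\operatorname{Im}\Omega_{s_j}$ outside $\mathcal N$ and vanishes near $D$.

By (P3), the class of this form is $\pm\lambda_j/2\pi$. Therefore
$$\lambda_j^2=2\pi^2\int_{Z_{s_j}\setminus\mathcal N}\Omega_{s_j}\wedge\overline\Omega_{s_j}+O(1).$$
If $s\notin S^\circ$, then $\Omega_s$ has a pole along $F_s$, so the corresponding integral on $Z_s$ is infinite. Fatou's lemma finishes the proof. ∎

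**Proof of Theorem B(1).** If $s_j\to0$, then Lemmas 4 and 5 and formula (2) give $\delta\to\infty$ for smooth fibres. The same lower bounds pass to fibres with RDPs by continuity of periods.

Conversely, suppose that a subsequence tends to $s\ne0$. If $s\in S^\circ$, then $\lambda_j^2$ is bounded along it. Otherwise Lemma 3 and (St) bound the depth from above. ∎

## 5. The degree of the period map

Let $\mathcal M$ be the space of points $s\in S_Y^\circ$ together with a marking of $\widetilde Z_s$ modulo $W_{\widetilde Z_s}$. By (P3), over a neighbourhood of $s$ this space is
$$\big(\operatorname{Def}(\widetilde Z_s,D)\times\{\text{markings}\}\big)/W_{\widetilde Z_s}.$$
So $\mathcal M$ is a Hausdorff complex manifold, $\mathcal M/\Gamma=S_Y^\circ$, and the period map is a local isomorphism. Let $\mathcal M_M$ be the preimage of $O_M$. At this stage it could be empty.

**Proposition 6.** *For $M\gg0$, the map $\mathcal M_M\to O_M$ is a finite covering.*

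*Proof.* By Theorem B(1), we can choose $M$ so that all points of depth greater than $M$ lie in a compact subset of $S$.

Take a sequence in $\mathcal M_M$ whose periods converge in $O_M$. A subsequence of its base points converges, and the limit lies in $S^\circ$ by Lemma 5. The isometry group of $\Lambda$ acts properly discontinuously on the vectors of positive square. So only finitely many markings occur in the local description above, and a subsequence converges in $\mathcal M_M$. The map is thus a proper local isomorphism. ∎

Since $O_M$ is connected, we can define
$$d(Y,D)=\frac{|G|}{|A|}\deg(\mathcal M_M\to O_M).$$
By (P2), $d(Y,D)=I(Y_\varphi)/|A|$ whenever $Y_\varphi$ is generic and sufficiently deep. By Theorem B(1), $d$ does not depend on the representative $S$. A corner blow-up only enlarges $\mathcal E$, so it does not change $d$ either.

**Proposition 7.** *Let $(Y,D)\to(Y',D')$ be an interior blow-up, with $D'$ negative definite. Then $d(Y,D)=d(Y',D')$.*

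*Proof.* We take both pairs generic. Let $E$ be the exceptional curve, meeting $D_i$, and pull back classes from $Y'$ to $Y$. Choose
$$c=kE+\sum a_lD'_l\in\Lambda,\qquad k>0.$$
Then $\Lambda_{\mathbb Q}=\Lambda'_{\mathbb Q}\oplus\mathbb Qc$ is an orthogonal sum, $c^2<0$ and $c\cdot E=-k$.

**A sequence of periods.** Choose $\lambda'\in\Lambda'_{\mathbb R}$ of positive depth, orthogonal to no nonzero element of $\Lambda'$. Fix a large number $b$, let $T_j\to\infty$, and put
$$\lambda_j=T_j\lambda'-bc,\qquad\varphi_j(\alpha)=e^{-\lambda_j\cdot\alpha}.$$
By avoiding countably many values of $T_j$, we arrange that $\lambda_j$ is orthogonal to no nonzero element of $\Lambda$. Then $Y_j=Y_{\varphi_j}$ is generic.

We have $\lambda_j\cdot E=bk$. Every other curve $E_1\in\mathcal E$ maps to a curve of $Y'$ not contained in $D'$, so $\lambda'\cdot E_1>0$ by (P1). By (P4),
$$\inf_{E_1\in\mathcal E\setminus\{E\}}\lambda_j\cdot E_1\longrightarrow\infty.\tag{8}$$
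Thus $\varphi_j\in O_M$ for large $j$, provided $bk>M$.

Contracting $E$ on $Y_j$ gives a generic pair $Y_j'$ with vector $T_j\lambda'$, whose depth tends to infinity. It remains to prove that $I(Y_j)/|A|=I'(Y'_j)/|A'|$ for large $j$.

**Limits in $S$.** Suppose $Z_{s_j}\cong Y_j$. By the choice of $M$, a subsequence of the $s_j$ tends to some $s\in S$. Lemma 5 gives $s\notin S^\circ$. The depth is bounded, so $s\ne0$.

By Lemma 3, $\widetilde Z_s$ has an interior $(-1)$-curve meeting $D$. By (St) and (8), this curve deforms to $E\subset Y_j$. Contract it in the family, and call the resulting limit surface $Z'$.

No interior $(-1)$-curve of $Z'$ meets $D'$. Otherwise the argument for (St) would bound the depth of $Y'_j$. By Lemma 1, $F_s$ is a cycle and all remaining interior blow-ups are on $F_s$.

Suppose there is such a blow-up. Then some nonzero $\alpha\in H_2(Z',\mathbb Z)$ is orthogonal to all components of $D'+F_s$. We have $\alpha^2<0$, since $Z'$ is of class VII. Represent $\alpha$ by a cycle disjoint from $D'\cup F_s$, and transport it to $Y'_j$.

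This gives classes $\alpha_j\in\Lambda'$ of square $\alpha^2$, over which the volume forms have bounded integrals. So $T_j\lambda'\cdot\alpha_j$ is bounded. By (P4), the $\alpha_j$ are constant on a subsequence. They are then orthogonal to $\lambda'$, which contradicts the choice of $\lambda'$.

Hence $e(s)=1$, and Proposition 2(b) gives $Z_s\cong Z(\xi)$. The period of $c$ on $Z(\xi)$ is $c_0\xi^k$, for a constant $c_0\ne0$. By continuity, $\xi$ lies in the finite set
$$\Xi=\{\xi:c_0\xi^k=e^{bc^2}\}.$$
We take $b$ large enough that Proposition 2(c) applies to every $\xi\in\Xi$.

**Limits in $S'\times\mathbb C^*$.** Blow up a variable point $\xi\in D'_i$ in the family $\mathcal Z'\to S'$. Since $(-1)$-curves are stable and contract in families, the resulting family is the universal deformation of $Z(\xi)$ at each point $(0,\xi)$.

The number $I'(Y'_j)$ counts isomorphisms from its fibres to $Y_j$ that send the exceptional curve to $E$. The parameters $(s',\xi)$ of these fibres satisfy $\xi\in\Xi$. They also satisfy $s'\to0$ as $j\to\infty$, by Theorem B(1).

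**Comparison.** Let $Z$ run through the isomorphism classes among the $Z(\xi)$ with $\xi\in\Xi$. Fix a small universal deformation of each. Let $\nu_j(Z)$ count the isomorphisms from its fibres to $Y_j$ that send the deformed exceptional curve to $E$. The two analyses of limits show that, for large $j$,
$$I(Y_j)=\sum_Z\nu_j(Z)\,\#\{s:Z_s\cong Z\},\qquad I'(Y_j')=\sum_Z\nu_j(Z)\,\#\{\xi:Z(\xi)\cong Z\}.$$
By Proposition 2(c), the first cardinality is $|A|/|\operatorname{Aut}Z|$. The second is $|A'|/|\operatorname{Aut}Z|$, because isomorphisms between the $Z(\xi)$ are exactly those induced by $A'$. The proposition follows. ∎

**Proposition 8.** *$d(Y,D)=1$ for every Looijenga pair with $D$ negative definite.*

*Proof.* Given two such pairs, choose toric models by (P1). Make corner blow-ups until the two oriented fans agree. Then make interior blow-ups until the numbers of points blown up on each boundary component agree. The resulting pairs are deformation equivalent, and negative definiteness is preserved throughout. By Proposition 7, $d$ is the same for all pairs.

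We compute it for the cusp $x^2+y^3+z^7+xyz=0$, a case treated by Looijenga [Lo]. Here $S$ is smooth and its general fibre is smooth, so $d>0$ by Theorem B(1).

The minimal dual cycle is a nodal curve of square $-1$. Up to corner blow-ups, $Y$ is the plane blown up at ten points of a nodal cubic. The groups $A$ and $G$ are trivial, and $\Lambda=E_{10}$ is unimodular and spanned by roots. The group $\Gamma$ is the Weyl group $W(E_{10})=O^+(\Lambda)$.

The universal cover $\mathcal T$ of $O_M$ is a convex tube domain in $\Lambda_{\mathbb C}$. The pull-back of $\mathcal M_M$ consists of $d$ copies of $\mathcal T$, permuted by $\Lambda\rtimes\Gamma$. This group is generated by reflections in the hyperplanes $\tau\cdot\alpha=l$, with $\alpha$ a root and $l\in\mathbb Z$.

Each such reflection has a fixed point in $\mathcal T$, by convexity. At that point $\varphi(\alpha)=1$. By (P2) and the definition of $\mathcal M$, the reflection fixes every point above it. So the group preserves each of the $d$ copies.

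It follows that $\{s\in S^\circ:\delta>M\}$ has $d$ connected components. Each contains points of arbitrarily large depth, so each accumulates at $0$. But the intersection of $S^\circ$ with a small ball about $0$ is connected and lies in $\{\delta>M\}$. Hence $d=1$. ∎

## 6. Proofs of the main theorems

**Theorem B.** Part (1) was proved in §4. Since $d=1$, the group $A$ acts transitively on the fibres of $\mathcal M_M\to O_M$. So $\mathcal M_M/A\cong O_M$, and dividing by $\Gamma$ gives (2).

In particular, $A$ is transitive on the connected components of $\mathcal M_M$. The space $S$ is smooth along $S^\circ$, so each of them maps into a unique irreducible component of $S_Y$. Every component of $S_Y$ is reached, by (1). Thus $S_Y$ is nonempty, $A$ permutes its components transitively, and $S_Y/A$ is irreducible.

Part (3) now follows from (1), (2) and the Riemann extension theorem on the normalization. ∎

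**Theorem A.** It remains to show that there are exactly $|G|$ components of type $(Y,D)$. The invariants used here are those of Looijenga and Wahl [LW].

The link $\partial\mathcal N$ has first homology $\mathbb Z\oplus N/(\sigma-1)N$. Its torsion subgroup is also the cokernel of the matrix $(D_i\cdot D_l)$. Since $\operatorname{Pic}Y$ is unimodular,
$$|A|=|\det(D_i\cdot D_l)|=|G|^2\,|\Lambda^*/\Lambda|.$$
So the covering $\mathcal M_M\to O_M$ has degree $|G|\,|\Lambda^*/\Lambda|$.

*Upper bound.* Take a loop in $\mathcal M_M$ avoiding the singular fibres, and let $w\in\pi_1(O_M)=\Lambda^*$ be its image. Its monodromy $h$ is trivial on $\operatorname{Pic}Y$ and can be taken to be the identity near $D$. By (P3), it acts on $H_2(Y\setminus D)$ by $\alpha\mapsto\alpha\pm w(\alpha)\gamma$.

Since $h$ has compact support in $Y\setminus D$, it has a variation map. Consider the composite
$$\operatorname{Pic}Y\to H^2(Y\setminus D)\xrightarrow{\operatorname{var}}H_2(Y\setminus D).$$
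Its image vanishes in $H_2(Y)$, so it lies in $\mathbb Z\gamma$. The composite also kills every $D_i$. By unimodularity it is given by pairing with an element of $\Lambda$. Its restriction to $\Lambda$ is $\pm w$, so $w\in\Lambda$.

Every connected component of $\mathcal M_M$ therefore has degree at least $|\Lambda^*/\Lambda|$. So $\mathcal M_M$, and hence $S_Y$, has at most $|G|$ components.

*Lower bound.* For a smooth fibre, consider the kernel of
$$H_1(\partial\mathcal N)\to H_1(Z_s\setminus D)\cong G.$$
It depends only on the smoothing component, and this dependence is $A$-equivariant. The torsion subgroup of $H_1(\partial\mathcal N)$ is generated by the meridians of $D$. It surjects onto $G$, because $Z_s$ is simply connected.

Write $A=(\sigma-1)^{-1}N/N$. An element $a\in A$ fixes the torsion subgroup pointwise and adds $\pm(\sigma-1)a$ to a generator of the free part. Every torsion element arises in this way. So the $A$-orbit of the kernel has exactly $|G|$ elements, and $S_Y$ has at least $|G|$ components. ∎
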